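\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Cok}{Coker}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\iC}{\widehat{\C}}
\newcommand{\FF}{\mathbb{F}}
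\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}

\begin{document}

\title{Deligne products of tensor categories: the imperfect field case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over an arbitrary field, braided tensor categories are closed under Deligne products and under extension of scalars. No growth condition is imposed. The symmetric case answers a question of Deligne from 1990. Following Shimizu and Yadav, we test rigidity on simple modules over an ind-algebra. This reduces the problem to purely inseparable extensions of degree $p$, which we treat by grouping a fourfold tensor product in two ways. We also show that, over every imperfect field, both statements fail without a braiding.
\end{abstract}

\maketitle

\section{Introduction}

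Let $\C$ and $\D$ be tensor categories over a field $k$, and let $K/k$ be a field extension. The Deligne product $\C\boxtimes\D$ and the extension of scalars $\C_K$ are abelian monoidal categories generated by rigid objects. If $k$ is perfect, they are again tensor categories. If $k$ is imperfect, a simple object can have an inseparable endomorphism algebra. For simple $S$ and $T$, the objects $S\boxtimes T$ and $K\otimes S$ then need not be semisimple, and their composition factors have no evident duals.

Whether $\C\boxtimes\D$ is nevertheless a tensor category, for symmetric $\C$ and $\D$, is a question of Deligne \cite{Del90}. Coulembier and Sherman \cite[\S1]{CS} record it as open, together with the question of whether $\C_K$ is always a tensor category. This paper answers both.

\subsection{Main results}
Our tensor categories are locally finite and satisfy $\End(\unit)=k$. The field $k$ is arbitrary. The first result concerns extension of scalars.

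\begin{maintheorem}\label{thm:A}
Let $\C$ be a braided tensor category over $k$. For every field extension $K/k$, the category $\C_K$ is a braided tensor category over $K$.
\end{maintheorem}

The second gives an affirmative answer to Deligne's question. A symmetric tensor category is called \emph{pretannakian}.

\begin{maintheorem}\label{thm:B}
If $\C$ and $\D$ are braided tensor categories over $k$, then so is $\C\boxtimes\D$. In particular, the Deligne product of two pretannakian categories is pretannakian.
\end{maintheorem}

The strategy comes from Shimizu and Yadav \cite{SY}, who study infinite simple current algebras in the ind-completion of a tensor category. They show that rigidity of a module category can be tested on simple modules, and that each simple module is induced from a finite subalgebra. We treat an algebraically closed extension of $k$ as an ind-algebra in the same way. In \cite{SY} the finite subalgebras are separable by hypothesis. Ours are not, and this is where a new argument is needed.

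The essential case is $K=k(t)$, where $t^p\in k$, $t\notin k$ and $p=\operatorname{char}k$. For $K$-modules $M$ and $N$ in $\C$, we must show that the difference of the two actions of $t$ on $M\otimes N$ has only Jordan blocks of size $p$. On $M\otimes N\otimes M\otimes N$ there are four actions $t_1,\dots,t_4$, and
\begin{equation}\label{eq:regroup}
(t_1-t_2)-(t_3-t_4)=(t_1-t_3)-(t_2-t_4).
\end{equation}
Given a shorter block, the left side produces a subquotient on which $(t_1-t_3)^{p-1}$ is nonzero. The right side shows that this operator vanishes there.

The braiding is used only to exchange the two middle factors. Our third result shows that it cannot be omitted, so the general question on extension of scalars has a negative answer. Recall that $\C$ has \emph{moderate growth} if, for each $X\in\C$, the length of $X^{\otimes n}$ grows at most exponentially in $n$.

\begin{maintheorem}\label{thm:C}
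Let $\operatorname{char}k=p>0$, let $a\in k\setminus k^p$, and put $K=k(a^{1/p})$. There is a tensor category $\C$ over $k$, of moderate growth, such that neither $\C_K$ nor $\C\boxtimes\C$ is rigid.
\end{maintheorem}

\subsection{Earlier work}
Deligne treated products over perfect fields in \cite[\S5]{Del90}, and extension of scalars of Tannakian categories in \cite{Del14}. Coulembier, Etingof, Ostrik and Pauwels \cite{CEOP} interpreted both constructions as abelian envelopes and enlarged the class of known cases, which includes the super-Tannakian categories. The case of finite tensor categories follows from the theorem of Coulembier, Stroi\'nski and Zorman \cite{CSZ} that simple algebras in them are exact.

The flatness theorems of \cite{CS} for simple commutative algebras, and the rigidity theorems for braided r-categories of Etingof and Penneys \cite{EP} and McRae \cite{McR}, require moderate growth. Theorems~\ref{thm:A} and~\ref{thm:B} do not. Nor do they follow from simplicity of the algebra $K$ alone, since a simple commutative ind-algebra in a pretannakian category need not be absolutely flat \cite{CS}.

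Reading off Jordan blocks from kernels and images in an abelian category is a technique used by Etingof and Ostrik for the Frobenius functor \cite{EO}. The closest precedent we know for Theorem~\ref{thm:C} is Skryabin's construction of Hopf algebras that are not flat over a finite-dimensional Hopf subalgebra \cite{Skr}. Comodule categories cannot themselves prove Theorem~\ref{thm:C}, because they remain tensor categories after any extension of scalars.

\subsection{Organization}
Section~\ref{sec:background} recalls two rigidity criteria and the constructions $\C_K$ and $\C\boxtimes\D$. Section~\ref{sec:reduction} reduces their rigidity to finite field extensions. Section~\ref{sec:inseparable} treats inseparable extensions and proves Theorems~\ref{thm:A} and~\ref{thm:B}. Section~\ref{sec:example} proves Theorem~\ref{thm:C}, using two analytic lemmas from Appendix~\ref{app}.

\section{Background}\label{sec:background}

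\subsection{Notations}
Categories and functors are $k$-linear, and associativity constraints are suppressed. The image of a subobject $U$ under a morphism $f$ is written $f(U)$. In an \emph{abelian monoidal category}, the product is bilinear and right exact in each variable.

As in \cite{EGNO}, a left dual $X^*$ comes with $\ev:X^*\otimes X\to\unit$ and $\coev:\unit\to X\otimes X^*$, and a right dual is written ${}^*X$. An object is \emph{rigid} if it has both duals.

\subsection{Tensor categories}
An essentially small abelian category is \emph{locally finite} if its objects have finite length and its Hom spaces are finite-dimensional. A \emph{tensor category over $k$} is a locally finite rigid abelian monoidal category with $\End(\unit)=k$. Its product is biexact and its unit is simple; see \cite[Proposition~1.17]{DM} and \cite[\S2.1]{CS}. The following facts are standard.

\begin{lemma}\label{lem:basic}
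Let $X$ and $Y$ be objects of a tensor category over $k$.
\begin{enumerate}
\item For $f\in\End(X)$ and $g\in\End(Y)$, we have
\[ \Img(f\otimes\id)\cap\Img(\id\otimes g)=\Img(f\otimes g). \]
\item The map $\End(X)\otimes_k\End(Y)\to\End(X\otimes Y)$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Put $U=\Img f$ and $V=\Img g$. By biexactness the three images are $U\otimes Y$, $X\otimes V$ and $U\otimes V$. The intersection of the first two is the kernel of $U\otimes Y\to U\otimes(Y/V)\hookrightarrow X\otimes(Y/V)$, which is the third.

(b) Put $P={}^*X\otimes X$ and $Q=Y\otimes Y^*$. Duality identifies the map with
\[ \Hom(\unit,P)\otimes_k\Hom(\unit,Q)\to\Hom(\unit,P\otimes Q). \]
Since $\unit$ is simple with endomorphism algebra $k$, the morphisms $\Hom(\unit,P)\otimes\unit\to P$ and $\Hom(\unit,Q)\otimes\unit\to Q$ are monic. So is their tensor product, and we apply $\Hom(\unit,-)$ to it.
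\end{proof}

\subsection{Two rigidity criteria}
The first criterion is well known; see for instance \cite[\S3]{CS}.

\begin{lemma}\label{lem:coker}
Let $\A$ be an abelian monoidal category with biexact product.
\begin{enumerate}
\item If $X$ and $Y$ have left duals and $h:X\to Y$ is a morphism, then $\Ker h^*$ is a left dual of $\Cok h$, and $\Cok h^*$ is a left dual of $\Ker h$. The same holds for right duals.
\item If every object of $\A$ is a quotient of a rigid object, then $\A$ is rigid.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Put $Q=\Cok h$ and $Q'=\Ker h^*$. The restriction of $\ev_Y$ to $Q'\otimes Y$ kills the image of $\id\otimes h$, so it descends to $Q'\otimes Q$. The composite $\unit\to Y\otimes Y^*\to Q\otimes Y^*$ is killed by $\id\otimes h^*$, so by exactness it factors through $Q\otimes Q'$. The zig-zag identities are inherited from $Y$, because $Y\to Q$ is epic and $Q'\to Y^*$ is monic. The other assertions follow by reversing the arrows, the product, or both.

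(b) Every object is the cokernel of a morphism between rigid objects.
\end{proof}

The second criterion does not assume exactness. It is due to Etingof and Penneys \cite{EP} in the braided case, and to Shimizu and Yadav in general.

\begin{theorem}[{\cite[Appendix~A]{SY}}]\label{thm:SY}
Let $\A$ be an abelian monoidal category in which every object has finite length and is a quotient of a rigid object. If all simple objects of $\A$ are rigid, then $\A$ is rigid.
\end{theorem}

The statement in \cite{SY} asks only for enough left flat and right flat objects. Rigid objects are flat on both sides.

\subsection{Extension of scalars}\label{subsec:scalars}
Let $\C$ be a tensor category with ind-completion $\iC$, and let $K/k$ be a field extension. A module over the algebra $K\otimes\unit\in\iC$ is an object $M\in\iC$ with a $k$-algebra map $K\to\End(M)$. Such modules form a $K$-linear abelian monoidal category, in which $M\otimes_KN$ is the largest quotient of $M\otimes N$ where the two actions agree. A braiding of $\C$ descends to it by naturality.

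We write $\C_K$ for the monoidal subcategory of finitely generated modules, that is, of quotients of the modules $K\otimes X$ with $X\in\C$. For $k\subset K\subset L$, the functor $L\otimes_K-:\C_K\to\C_L$ is monoidal. In particular, each $K\otimes X$ is rigid.

As a linear category, $\C$ is the category of finite-dimensional comodules over a $k$-coalgebra $\Gamma$ \cite{Tak}. Then $\C_K$ is the category of finite-dimensional comodules over the $K$-coalgebra $K\otimes_k\Gamma$. Hence $\C_K$ is locally finite over $K$, and $L\otimes_K-$ is exact and faithful. The unit of $\C_K$ has endomorphism algebra $\Hom(\unit,K\otimes\unit)=K$. Thus $\C_K$ is a tensor category over $K$ exactly when it is rigid.

If $L/k$ is finite, then $\C_L$ consists of the $L$-modules in $\C$. For an intermediate field $K$, we then have $(\C_K)_L=\C_L$ as monoidal categories.

\subsection{Deligne products}\label{subsec:deligne}
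Let $\C$ and $\D$ be tensor categories with coalgebras $\Gamma$ and $\Gamma'$. We recall the following from \cite[\S5]{Del90}. The category $\C\boxtimes\D$ consists of the finite-dimensional comodules over $\Gamma\otimes_k\Gamma'$, and $X\boxtimes Y=X\otimes_kY$. The bifunctor $\boxtimes$ is biexact, it satisfies
\begin{equation}\label{eq:End-box}
\End(X\boxtimes Y)=\End(X)\otimes_k\End(Y),
\end{equation}
and it is universal among bifunctors to abelian categories that are right exact in each variable. The same holds for more factors. The universal property makes $\C\boxtimes\D$ an abelian monoidal category with
\[ (X\boxtimes Y)\otimes(X'\boxtimes Y')=(X\otimes X')\boxtimes(Y\otimes Y'). \]
It is braided, or symmetric, when $\C$ and $\D$ are.

Each $X\boxtimes Y$ is rigid. Every object of $\C\boxtimes\D$ is a module over $A\otimes_kA'$, where $A$ and $A'$ are dual to finite-dimensional subcoalgebras of $\Gamma$ and $\Gamma'$. It is therefore a quotient of some $X\boxtimes Y$. Again, $\C\boxtimes\D$ is a tensor category exactly when it is rigid.

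\section{Reduction to finite extensions}\label{sec:reduction}

This section carries the method of \cite{SY} over to field extensions. No braiding is needed.

\smallskip
\noindent\textbf{Convention.} Here $\C$ and $\D$ are tensor categories over $k$.

\begin{theorem}\label{thm:reduction}
Suppose that $\C_L$ and $\D_L$ are rigid for every finite extension $L/k$.
\begin{enumerate}
\item For every extension $K/k$, the category $\C_K$ is a tensor category over $K$.
\item The category $\C\boxtimes\D$ is a tensor category over $k$.
\end{enumerate}
\end{theorem}

We prove rigidity over an algebraically closed field first, and then descend.

\subsection{Rigidity of simple modules}

\begin{lemma}\label{lem:closed}
Under the hypothesis of Theorem~\ref{thm:reduction}, let $\Omega$ be an algebraically closed extension of $k$. Then $\C_\Omega$, $\D_\Omega$ and their Deligne product over $\Omega$ are rigid.
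\end{lemma}
\begin{proof}
A simple object $S$ of $\C_\Omega$ is a simple module over $\Omega\otimes_kA$, where $A$ is dual to a finite-dimensional subcoalgebra of $\Gamma$. The algebra $A$ has a splitting field $L\subset\Omega$ that is finite over $k$. Hence $S\cong\Omega\otimes_LM$ for some $M\in\C_L$. Since $M$ is rigid and $\Omega\otimes_L-$ is monoidal, $S$ is rigid. By Theorem~\ref{thm:SY}, $\C_\Omega$ is rigid. The same applies to $\D_\Omega$.

As $\Omega$ is algebraically closed, every simple object of $\C_\Omega\boxtimes_\Omega\D_\Omega$ has the form $S\boxtimes T$. Such objects are rigid, so Theorem~\ref{thm:SY} applies once more.
\end{proof}

\subsection{Descent}

\begin{lemma}\label{lem:descent}
Let $F:\A\to\B$ be an exact faithful functor between abelian monoidal categories, with a natural isomorphism $F(V\otimes W)\cong F(V)\otimes F(W)$. If $\B$ is rigid and every object of $\A$ is a quotient of a rigid object, then $\A$ is rigid.
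\end{lemma}
\begin{proof}
The product of $\B$ is biexact, and $F$ preserves and reflects exactness. So the product of $\A$ is biexact, and Lemma~\ref{lem:coker}(b) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
(a) Let $\Omega$ be an algebraic closure of $K$. Apply Lemmas~\ref{lem:closed} and~\ref{lem:descent} to $\Omega\otimes_K-:\C_K\to\C_\Omega$.

(b) Let $\Omega$ be an algebraic closure of $k$. The identification
\[ \Omega\otimes_k(\Gamma\otimes_k\Gamma')=(\Omega\otimes_k\Gamma)\otimes_\Omega(\Omega\otimes_k\Gamma') \]
gives an exact faithful functor $F=\Omega\otimes_k-$ from $\C\boxtimes\D$ to $\C_\Omega\boxtimes_\Omega\D_\Omega$. It sends $X\boxtimes Y$ to $(\Omega\otimes X)\boxtimes(\Omega\otimes Y)$. The functors $F(V\otimes W)$ and $F(V)\otimes F(W)$ are right exact in each variable, and are naturally isomorphic for $V=X\boxtimes Y$ and $W=X'\boxtimes Y'$. By the universal property they are isomorphic. Now apply Lemmas~\ref{lem:closed} and~\ref{lem:descent}.
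\end{proof}

\section{Purely inseparable extensions}\label{sec:inseparable}

In this section we verify the hypothesis of Theorem~\ref{thm:reduction} for braided categories. The main step is Theorem~\ref{thm:degree-p}.

\smallskip
\noindent\textbf{Convention.} In \S\S\ref{subsec:free}--\ref{subsec:degree-p}, the field $k$ has characteristic $p>0$, and $K=k(t)$ with $t^p=a\in k\setminus k^p$. We fix a tensor category $\C$ over $k$.

\subsection{Free nilpotent endomorphisms}\label{subsec:free}

\begin{definition}
An endomorphism $x$ of an object of an abelian category is \emph{free} if $x^p=0$ and $\Ker x^{p-1}=\Img x$.
\end{definition}

For a vector space, this means that all Jordan blocks have size $p$. A free endomorphism satisfies
\begin{equation}\label{eq:free}
\Ker x^j=\Img x^{p-j}\qquad(1\le j\le p-1).
\end{equation}
Indeed, $\Ker x^j\subset\Img x$ gives $\Ker x^j=x(\Ker x^{j+1})$, so \eqref{eq:free} follows by descending induction on $j$.

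For $M\in\C_K$, let $t_M\in\End_\C(M)$ be the action of $t$. For $M,N\in\C_K$, put
\[ x_{M,N}=t_M\otimes\id_N-\id_M\otimes t_N\in\End_\C(M\otimes N). \]
Then $x_{M,N}^p=0$ and $M\otimes_KN=\Cok x_{M,N}$.

\begin{lemma}\label{lem:rigid-free}
The category $\C_K$ is rigid if and only if $x_{M,N}$ is free for all $M,N\in\C_K$.
\end{lemma}
\begin{proof}
Suppose that all $x_{M,N}$ are free. Take a short exact sequence in $\C_K$ and tensor it in $\C$, on either side, with an object of $\C_K$. The result is an exact sequence $0\to B'\to B\to B''\to0$ with compatible free endomorphisms $x'$, $x$ and $x''$. By \eqref{eq:free}, the morphism $\Ker x\to\Ker x''$ is the morphism $\Img x^{p-1}\to\Img(x'')^{p-1}$, which is epic. By the snake lemma,
\[ 0\to\Cok x'\to\Cok x\to\Cok x''\to0 \]
is exact. Thus $\otimes_K$ is biexact, and $\C_K$ is rigid by Lemma~\ref{lem:coker}(b).

Conversely, suppose that $\C_K$ is rigid. Let $K$ act on $K\otimes N$ through the first factor, and consider its $K$-linear endomorphism $y=t\otimes\id-\id\otimes t_N$. Let $\iota:N\to K\otimes N$ be the inclusion of $1\otimes N$. The morphism $(y^j\iota)_{0\le j<p}:N^{\oplus p}\to K\otimes N$ is unitriangular with respect to the basis $(t^j)$ of $K$, hence invertible. Since $y^p=0$, it follows that $y$ is free. The exact functor $M\otimes_K-$ sends $y$ to $x_{M,N}$, so $x_{M,N}$ is free.
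\end{proof}

\subsection{A criterion for freeness}
The next proposition exploits \eqref{eq:regroup}. We will apply it to both $\otimes$ and $\boxtimes$.

\begin{proposition}\label{prop:key}
Let $\odot:\A\times\A\to\E$ be a biexact bilinear functor of abelian categories such that $\End(U)\otimes_k\End(U')\to\End(U\odot U')$ is injective for all $U,U'\in\A$. Let $\alpha$ and $\beta$ be commuting endomorphisms of $B\in\A$ with $\alpha^p=\beta^p=a\,\id_B$. On $B\odot B$, put
\[ f=\alpha\odot\id-\id\odot\alpha,\qquad g=\beta\odot\id-\id\odot\beta. \]
If
\begin{equation}\label{eq:independent}
\Img f^{p-1}\cap\Img g^{p-1}=\Img(f^{p-1}g^{p-1}),
\end{equation}
then $x=\alpha-\beta$ is free.
\end{proposition}
\begin{proof}
We have $x^p=0$ and $f^p=g^p=0$. All endomorphisms of $B\odot B$ used below commute with each other. Put
\[ D=f-g=x\odot\id-\id\odot x. \]

\emph{Step 1: the expression $D=f-g$.} As $f^{p-1}-g^{p-1}$ is a multiple of $D$, the morphisms $f^{p-1}$ and $g^{p-1}$ agree on $\Ker D$. So \eqref{eq:independent} gives $f^{p-1}(\Ker D)\subset\Img(f^{p-1}g^{p-1})$. Since $g^p=0$, we have
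\[ f^{p-1}g^{p-1}=(D+g)^{p-1}g^{p-1}=D^{p-1}g^{p-1}. \]
Therefore
\begin{equation}\label{eq:kill}
f^{p-1}(\Ker D)\subset\Img D^{p-1}.
\end{equation}

\emph{Step 2: two nonzero subquotients of $B$.} Assume that $x$ is not free, so that $\Ker x^{p-1}\not\subset\Img x$. Let $i$ be minimal such that $Z=\Ker x^i$ is not contained in $\Img x$. Then $1\le i\le p-1$. Let $U$ be the image of $x^{i-1}(Z)$ in $\Cok x^{p-1}$, and let $U'$ be the image of $Z$ in $\Cok x$.

We have $U'\ne0$ by the choice of $i$. If $U=0$, then
\[ x^{i-1}(Z)\subset\Img x^{p-1}\subset\Img x^i=x^{i-1}(\Img x). \]
This gives $Z\subset\Img x+\Ker x^{i-1}$, and the right side equals $\Img x$ by minimality of $i$. This contradicts the choice of $i$, so $U\ne0$.

Since $\alpha$ commutes with $x$, it induces endomorphisms $\alpha_U$ and $\alpha_{U'}$ with $p$-th power $a$. They define algebra maps $K\to\End(U)$ and $K\to\End(U')$, which are injective because $K$ is a field. By hypothesis, $K\otimes_kK\to\End(U\odot U')$ is then injective. The element $(t\otimes1-1\otimes t)^{p-1}$ of $K\otimes_kK$ is nonzero, since its coefficient at $t^{p-1}\otimes1$ is $1$. Hence
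\begin{equation}\label{eq:survive}
(\alpha_U\odot\id-\id\odot\alpha_{U'})^{p-1}\ne0.
\end{equation}

\emph{Step 3: the expression $D=x\odot\id-\id\odot x$.} Put
\[ w=\sum_{j=0}^{i-1}x^{i-1-j}\odot x^j. \]
Then $Dw=x^i\odot\id-\id\odot x^i$, so $Y=w(Z\odot Z)$ is contained in $\Ker D$. Let
\[ q:B\odot B\to\Cok x^{p-1}\odot\Cok x \]
be the projection. It kills the images of $x^{p-1}\odot\id$ and $\id\odot x$. Therefore
\[ qD^{p-1}=0\qquad\text{and}\qquad qw=q\,(x^{i-1}\odot\id). \]
By biexactness, the second equation shows that $q(Y)$ is the subobject $U\odot U'$.

The morphism $f$ descends to an endomorphism $\bar f$ of the target of $q$. Its restriction to $U\odot U'$ is $\alpha_U\odot\id-\id\odot\alpha_{U'}$. By \eqref{eq:kill},
\[ \bar f^{\,p-1}(U\odot U')=q\bigl(f^{p-1}(Y)\bigr)\subset q(\Img D^{p-1})=0. \]
This contradicts \eqref{eq:survive}.
\end{proof}

\subsection{Extensions of degree $p$}\label{subsec:degree-p}

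\begin{theorem}\label{thm:degree-p}
The category $\C_K$ is rigid in each of the following cases:
\begin{enumerate}
\item $\C$ is braided;
\item $\C\boxtimes\C$ is rigid.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $M,N\in\C_K$. Put $B=M\otimes N$, $\alpha=t_M\otimes\id$ and $\beta=\id\otimes t_N$, so that $\alpha-\beta=x_{M,N}$. By Lemma~\ref{lem:rigid-free}, it suffices to verify the hypotheses of Proposition~\ref{prop:key}.

(a) Take $\odot=\otimes$. The injectivity hypothesis is Lemma~\ref{lem:basic}(b). By naturality of the braiding $c$, the isomorphism
\[ \id_M\otimes c_{N,M}\otimes\id_N:B\otimes B\to(M\otimes M)\otimes(N\otimes N) \]
carries $f$ to $x_{M,M}\otimes\id$ and $g$ to $\id\otimes x_{N,N}$. So \eqref{eq:independent} follows from Lemma~\ref{lem:basic}(a).

(b) Take $\odot=\boxtimes$. The injectivity hypothesis is \eqref{eq:End-box}. Under the identification $B\boxtimes B=(M\boxtimes M)\otimes(N\boxtimes N)$, the morphism $f$ acts only on the first factor and $g$ only on the second. So \eqref{eq:independent} follows from Lemma~\ref{lem:basic}(a) in the tensor category $\C\boxtimes\C$.
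\end{proof}

\subsection{Arbitrary extensions and Deligne products}
Now $k$ is again arbitrary.

\begin{proposition}\label{prop:finite}
If $\C$ is a braided tensor category over $k$ and $L/k$ is finite, then $\C_L$ is rigid.
\end{proposition}
\begin{proof}
We use induction on $[L:k]$, for all fields $k$ at once. Suppose that $L\ne k$. There is an intermediate field $K\ne k$ that is either separable over $k$ or purely inseparable of degree $p$.

In the first case, $K$ is a direct summand of the bimodule $K\otimes_kK$. Hence every $M\in\C_K$ is a direct summand of the rigid module $K\otimes M$, and so is rigid. In the second case, $\C_K$ is rigid by Theorem~\ref{thm:degree-p}(a). Either way, $\C_K$ is a braided tensor category over $K$, and the induction hypothesis applies to $(\C_K)_L=\C_L$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Proposition~\ref{prop:finite} supplies the hypothesis of Theorem~\ref{thm:reduction}. The braidings are those of \S\S\ref{subsec:scalars}--\ref{subsec:deligne}.
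\end{proof}

In particular, pretannakian categories over any field have binary coproducts.

\begin{corollary}
Let $F:\C\to\E$ and $G:\D\to\E$ be exact symmetric monoidal functors between pretannakian categories over $k$. Then $X\boxtimes Y\mapsto F(X)\otimes G(Y)$ extends, uniquely up to isomorphism, to an exact symmetric monoidal functor $\C\boxtimes\D\to\E$.
\end{corollary}
\begin{proof}
The universal property gives a unique right exact symmetric monoidal extension. By Theorem~\ref{thm:B}, duality is an anti-equivalence of $\C\boxtimes\D$. A monoidal functor commutes with duality, so the extension is also left exact.
\end{proof}

\section{A counterexample without braiding}\label{sec:example}

We now prove Theorem~\ref{thm:C}. The construction has three steps:
\begin{enumerate}
\item attach a tensor category over $k$ to an infinite-dimensional $K$-bimodule $W$;
\item produce an object of it from an infinite chain of duals;
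\item let $K$ act on that object so that the freeness condition fails.
\end{enumerate}

\smallskip
\noindent\textbf{Convention.} Let $K=k(t)$ with $t^p=a\in k\setminus k^p$. A \emph{bimodule} is a $K$-bimodule on which the two actions of $k$ agree. We write $XY$ for $X\otimes_KY$. This product is biexact, and the finite-dimensional bimodules form a rigid category. Put $R=K\otimes_kK$, the free bimodule of rank one.

\subsection{The centralizer of a bimodule}
We use a variant of the monoidal centralizer; compare \cite{Maj}. For bimodules $U$ and $U'$, let $\Z(U,U')$ be the category of pairs $(X,u)$, where $X$ is a finite-dimensional bimodule and $u:UX\to XU'$ is a bimodule isomorphism. A morphism $(X,u)\to(X',u')$ is a bimodule map $h$ with $(h\otimes\id)u=u'(\id\otimes h)$.

By biexactness, $\Z(U,U')$ is abelian and the forgetful functor to bimodules is exact and faithful. The products
\[ \Z(U,U')\times\Z(U',U'')\to\Z(U,U''),\qquad (X,u)(Y,v)=\bigl(XY,(\id\otimes v)(u\otimes\id)\bigr), \]
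make these categories the Hom categories of a bicategory.

The \emph{mate} of a bimodule map $u:UX\to XU'$ is the composite
\[ u^\sharp:X^*U\xrightarrow{\id\otimes\coev}X^*UXX^*\xrightarrow{\id\otimes u\otimes\id}X^*XU'X^*\xrightarrow{\ev\otimes\id}U'X^*. \]
Taking mates is a bijection. Its inverse sends $v$ to $(\id\otimes\ev)(\id\otimes v\otimes\id)(\coev\otimes\id)$.

\begin{lemma}\label{lem:mate}
Let $(X,u)\in\Z(U,U')$, and suppose that $u^\sharp$ has an inverse $v$. Then $(X^*,v)\in\Z(U',U)$ is a left dual of $(X,u)$.
\end{lemma}
\begin{proof}
The zig-zag identities give
\begin{align*}
(\ev\otimes\id_{U'})(\id_{X^*}\otimes u)&=(\id_{U'}\otimes\ev)(u^\sharp\otimes\id_X),\\
(u\otimes\id_{X^*})(\id_U\otimes\coev)&=(\id_X\otimes u^\sharp)(\coev\otimes\id_U).
\end{align*}
Precompose the first equation with $v\otimes\id_X$, and postcompose the second with $\id_X\otimes v$. The results say that $\ev$ and $\coev$ are morphisms in $\Z(U',U')$ and $\Z(U,U)$, respectively.
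\end{proof}

Let $\C(W)$ be the full subcategory of $\Z(W,W)$ of objects all of whose iterated left and right duals exist.

\begin{lemma}\label{lem:CW}
If $W$ has a sub-bimodule isomorphic to $R$, then $\C(W)$ is a tensor category over $k$ of moderate growth. Its forgetful functor to bimodules is exact.
\end{lemma}
\begin{proof}
The subcategory $\C(W)$ contains the unit and is closed under direct sums, products and duals. It is closed under kernels and cokernels by repeated use of Lemma~\ref{lem:coker}(a). So it is rigid and abelian, and the forgetful functor is exact and faithful. It follows that $\C(W)$ is locally finite, and that the $n$-th power of $(X,u)$ has length at most $(\dim_KX)^n$.

An endomorphism of the unit is an element $\lambda\in K$ with $\lambda w=w\lambda$ for all $w\in W$. Taking $w=1\otimes1\in R$ gives $\lambda\otimes1=1\otimes\lambda$, so $\lambda\in k$.
\end{proof}

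\subsection{An infinite chain of duals}
Choose bimodules $P_n$ ($n\in\bZ$) with $P_0=R$ and $P_{n+1}=P_n^*$. Since $\Hom_k(K,k)\cong K$ as a $K$-module, every $P_n$ is isomorphic to $R$. Put
\[ X_n=K\oplus P_n, \]
so that $X_{n+1}=X_n^*$. The projections $e_n\in\End(X_n)$ onto $K$ satisfy $e_n^*=e_{n+1}$. The bimodule $X_n$ has dimension $p+1$ over $K$ on either side. Hence
\begin{equation}\label{eq:RX}
RX_n\cong R^{\oplus(p+1)}\cong X_nR.
\end{equation}

Let $\FF=k((z))$ with its $z$-adic absolute value. Let $E$ be the Banach space of sequences in $\FF$ tending to zero. Let $s$ and $s'$ be the forward and backward shifts of $E$ by $p+1$ places. Then $s's=\id$ and $E=E_0\oplus s(E)$, where $E_0=\Ker s'$ has dimension $p+1$. Define bimodules
\[ V=E\otimes_kK,\qquad F=\FF\otimes_kR,\qquad W=V\oplus F, \]
where $K$ acts on the second factors. The left and right actions of $K$ on $V$ agree, while $W$ contains a copy of $R$. Put $U_n=W$ for even $n$ and $U_n=V$ for odd $n$.

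\begin{proposition}\label{prop:chain}
There are bimodule isomorphisms $u_n:U_nX_n\to X_nU_{n+1}$ \textup{(}$n\in\bZ$\textup{)} such that $u_n^\sharp=u_{n+1}^{-1}$ for all $n$.
\end{proposition}
\begin{proof}
If $X$ and $Y$ are finite-dimensional bimodules, a choice of bases identifies $XU_nY$ with a finite direct sum of copies of $U_n$. It is thus a Banach space over $\FF$, with a topology independent of the bases. The actions of $K$, and the maps induced by bimodule maps in $X$ and $Y$, are bounded. Ranks of operators are taken over $\FF$.

\emph{Step 1: a solution modulo finite rank.} Identify both $VX_n$ and $X_nV$ with $E\otimes_kX_n$. For an operator $\phi$ on $E$, put
\[ T_n(\phi)=\id\otimes e_n+\phi\otimes(\id-e_n). \]
Let $\pi:W\to V$ and $\iota:V\to W$ be the projection and the inclusion. Define $b_n:U_nX_n\to X_nU_{n+1}$ by the formulas on the left below. Since $e_n^*=e_{n+1}$, its mate is given by the formulas on the right:
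\begin{align*}
b_n&=T_n(s)(\pi\otimes\id), & b_n^\sharp&=T_{n+1}(s)(\id\otimes\pi) &&(n\text{ even}),\\
b_n&=(\id\otimes\iota)T_n(s'), & b_n^\sharp&=(\iota\otimes\id)T_{n+1}(s') &&(n\text{ odd}).
\end{align*}
We have $s's=\id$ and $\pi\iota=\id$, while $ss'-\id$ and $\iota\pi-\id$ have finite rank. Hence $b_n^\sharp$ and $b_{n+1}$ are mutually inverse modulo operators of finite rank.

\emph{Step 2: invertible perturbations.} Let $\U_n$ be the set of bounded $\FF$-linear bimodule maps $U_nX_n\to X_nU_{n+1}$ that differ from $b_n$ by a compact operator. It is a complete metric space under the operator norm. We claim that it contains an invertible map.

By \eqref{eq:RX}, each of $FX_n$, $X_nF$ and $E_0\otimes_kP_n$ is isomorphic to $F^{\oplus(p+1)}$ by an $\FF$-linear bimodule map. For even $n$, the map $b_n$ kills $FX_n$ and sends $VX_n$ isomorphically onto a complement of $E_0\otimes_kP_n$. Adding an isomorphism $FX_n\to E_0\otimes_kP_n$ makes it invertible. For odd $n$, the map $b_n$ kills $E_0\otimes_kP_n$ and sends the complement $(E\otimes_kK)\oplus(s(E)\otimes_kP_n)$ isomorphically onto $X_nV$. Adding an isomorphism $E_0\otimes_kP_n\to X_nF$ makes it invertible. Both corrections have finite rank, which proves the claim.

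\emph{Step 3: compatibility for all $n$.} Define $\U_n'$ like $\U_n$, with $b_n^\sharp$ in place of $b_n$. The mate of a map is obtained by taking a finite direct sum of copies of it and composing with fixed bounded maps. The same is true of the inverse operation. Both operations are therefore continuous and preserve compactness, so $\sharp:\U_n\to\U_n'$ is a homeomorphism.

By Step 1, and because the compact operators form an ideal, inversion is a homeomorphism between the invertible elements of $\U_n'$ and those of $\U_{n+1}$. By Step 2 both sets are nonempty. By Lemma~\ref{lem:dense} they are open and dense. Thus $u\mapsto(u^\sharp)^{-1}$ is a homeomorphism from a dense open subset of $\U_n$ onto a dense open subset of $\U_{n+1}$. Lemma~\ref{lem:baire} now provides $u_n\in\U_n$ with $u_{n+1}=(u_n^\sharp)^{-1}$ for all $n\in\bZ$. In particular, every $u_n$ is invertible.
\end{proof}

\subsection{Failure of rigidity}

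\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\C=\C(W)$. By Lemma~\ref{lem:CW}, it is a tensor category over $k$ of moderate growth. Take $u_n$ as in Proposition~\ref{prop:chain}, and put $\mathbf X_n=(X_n,u_n)\in\Z(U_n,U_{n+1})$. By Lemma~\ref{lem:mate}, $\mathbf X_{n+1}$ is a left dual of $\mathbf X_n$ for every $n\in\bZ$. Hence $S=\mathbf X_0\mathbf X_1\in\Z(W,W)$ has all iterated duals, so $S\in\C$.

Let $r$ be right multiplication by $t$ on $X_0$. It is a bimodule map because $K$ is commutative. The map $\id_W\otimes r$ is the right action of $t$ on $WX_0$. Since the two actions of $K$ on $V$ agree, $r\otimes\id_V$ is the right action of $t$ on $X_0V$. As $u_0$ is right $K$-linear, $r$ is an endomorphism of $\mathbf X_0$. Therefore $t_S=r\otimes\id_{X_1}$ is an endomorphism of $S$ with $t_S^p=a\,\id_S$. It makes $S$ an object of $\C_K$.

The underlying bimodule of $S\otimes S$ is $X_0X_1X_0X_1$. The operator $x_{S,S}$ preserves each of the sixteen summands obtained from the decompositions $X_n=K\oplus P_n$. On the summand $KKKK\cong K$ it acts as $t-t=0$. This summand lies in $\Ker x_{S,S}^{p-1}$ and meets $\Img x_{S,S}$ in zero. Since the forgetful functor is exact, $x_{S,S}$ is not free in $\C$.

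By Lemma~\ref{lem:rigid-free}, $\C_K$ is not rigid. By Theorem~\ref{thm:degree-p}(b), neither is $\C\boxtimes\C$.
\end{proof}

\appendix

\section{Compact perturbations}\label{app}

We work with Banach spaces over $\FF=k((z))$. An operator is \emph{compact} if it is a norm limit of bounded operators of finite rank. The first lemma belongs to Serre's Fredholm theory \cite{Ser}. We include a direct proof.

\begin{lemma}\label{lem:dense}
Let $b:Y\to Y'$ be a bounded operator, and let $\mathcal K$ be a linear space of compact operators $Y\to Y'$. If $b+\mathcal K$ contains an invertible operator, then its invertible elements form a dense open subset.
\end{lemma}
\begin{proof}
Openness follows from the geometric series. Let $u,v\in b+\mathcal K$ with $v$ invertible, and put $\kappa=v^{-1}(u-v)$. The operators $v(1+\lambda\kappa)$, for $\lambda\in\FF$, lie in $b+\mathcal K$ and tend to $u$ as $\lambda\to1$. It suffices to show that $1+\lambda\kappa$ is invertible for all but finitely many $\lambda$ with $|\lambda|\le1$.

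Write $\kappa=\kappa_0+\gamma\delta$, where $\|\kappa_0\|<1$ and the maps $\delta:Y\to\FF^m$ and $\gamma:\FF^m\to Y$ are bounded. For $|\lambda|\le1$,
\[ 1+\lambda\kappa=(1+\lambda\kappa_0)\bigl(1+\lambda(1+\lambda\kappa_0)^{-1}\gamma\delta\bigr). \]
This is invertible whenever the $m\times m$ matrix $1+\lambda\delta(1+\lambda\kappa_0)^{-1}\gamma$ is. The determinant of that matrix is a power series in $\lambda$ with constant term $1$, convergent for $|\lambda|\le1$. By Strassman's theorem, it has only finitely many zeros there.
\end{proof}

\begin{lemma}\label{lem:baire}
Let $\U_n$ \textup{(}$n\in\bZ$\textup{)} be nonempty complete metric spaces. For each $n$, let $\varphi_n$ be a homeomorphism from a dense open subset of $\U_n$ onto a dense open subset of $\U_{n+1}$. Then there are $u_n\in\U_n$ with $\varphi_n(u_n)=u_{n+1}$ for all $n$.
\end{lemma}
\begin{proof}
Homeomorphisms between dense open subsets are closed under inversion and under composition of partial maps. Composing the $\varphi_j$, or their inverses, gives for each $n$ a partial map $\psi_n$ from $\U_0$ to $\U_n$ with dense open domain. By the Baire category theorem, some $u_0$ lies in all of these domains. Put $u_n=\psi_n(u_0)$.
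\end{proof}

\end{document}
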